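\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sym}{\operatorname{Sym}_n}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\I}{{\mathcal I}}

\title{Gaussian domination and Strichartz inequalities with many time variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that every function in $L^2(\R^n)$ is dominated by one probability distribution of Gaussians, simultaneously in all $L^r$ norms and after every metaplectic operator. Consequently, for $q\geq 2r$, an $L^q_tL^r_x$ inequality for an arbitrary family of quadratic evolutions and an arbitrary measure in $t$ holds if and only if it holds for Gaussians. In this range of exponents, and for any number of space and time variables, the result gives a curvature condition which is necessary and sufficient for best-possible Strichartz inequalities, uniform endpoint inequalities for polynomial families with the optimal weight, and the exact exponents for every quadratic manifold. No dispersive estimate is used. The proof applies the visibility lemma behind the testing criterion for Radon-like transforms \cite{testing} to Wigner functions.
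\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Formulation and main theorems}

Strichartz inequalities began as a reading of the Tomas--Stein restriction theorem \cite{tomas} in the language of evolution equations \cite{strichartz}, and took their mixed-norm form in work of Ginibre and Velo \cite{gv} and Keel and Tao \cite{kt}. Much less is known when there are several time variables, that is, for frequency surfaces of higher codimension. Christ \cite{christ} found the sharp condition for quadratic surfaces of codimension two. Mockenhaupt \cite{mock} gave a sufficient condition in any codimension and treated certain highly symmetric examples; see Cao, Li, Miao, and Pang \cite{clmp} for refinements and a comparison of the competing notions of curvature. These arguments rest on the decay of the propagator between two times, which is measured by a determinant. In higher codimension this determinant can vanish too often, or even identically, for surfaces which are well curved in the affine sense of \cite{oberlincond,dmv}.

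The theory of Radon-like transforms met the same obstacle in the form of rotational curvature. Gressman removed it by showing that boundedness on a critical scaling line is decided by testing on ellipsoids \cite{testing}, and that best-possible $L^p$ improvement is governed by a semistability condition \cite{curvature,sublevel}. This paper establishes counterparts of both results for Schr\"odinger evolutions, whenever the time exponent is at least twice the space exponent. Gaussians take the place of ellipsoids.

Let $\Sym$ be the space of real symmetric $n\times n$ matrices with the Hilbert--Schmidt inner product. For $A\in\Sym$, let
\[ U_Au(x):=\int_{\R^n} e^{2\pi i x\cdot\xi+\pi i A\xi\cdot\xi}\,\widehat u(\xi)\,d\xi . \]
These are examples of metaplectic operators, whose definition is recalled in Section \ref{wignersec}. Other examples are the fractional Fourier transforms and the propagators of time-dependent quadratic Hamiltonians. A Gaussian will always mean a function $g$ with
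\begin{equation}\label{gaussdef}
\widehat g(\xi)=c\,e^{\pi i X\xi\cdot\xi-\pi|P^{-1}\xi|^2},
\end{equation}
where $X,P\in\Sym$, $P$ is positive definite, and $c>0$ is chosen so that $\|g\|_2=1$. The operator norm $\|P\|$ is called the bandwidth of $g$. The main result is as follows.

\begin{theorem}\label{dom}
There is a constant $C$, depending only on $n$, with the following property. For every $u\in L^2(\R^n)$ with $\|u\|_2=1$, there is a Borel probability measure $\mu$ on the set of Gaussians such that
\begin{equation}\label{domineq}
\|Uu\|_{r}\leq C\left(\int \|Ug\|_{r}^{2r}\,d\mu(g)\right)^{\frac1{2r}}
\end{equation}
for every metaplectic operator $U$ and every $r\in[2,\infty)$. If $\widehat u$ is supported where $|\xi|\leq\lambda$, then $\mu$ may be taken to be carried by Gaussians of bandwidth at most $C\lambda$.
\end{theorem}

Since $\mu$ does not depend on $U$, the inequalities of Jensen and Tonelli give the following testing criterion at once.

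\begin{corollary}\label{test}
Let $\{U_t\}$ be any measurable family of metaplectic operators indexed by a $\sigma$-finite measure space $(\Omega,\nu)$. If $r\geq2$ and $2r\leq q<\infty$, then
\begin{equation}\label{testineq}
\left(\int_\Omega\|U_tu\|_r^q\,d\nu(t)\right)^{\frac1q}\leq C\,\|u\|_2\,\sup_g\left(\int_\Omega\|U_tg\|_r^q\,d\nu(t)\right)^{\frac1q},
\end{equation}
where the supremum is over Gaussians and $C$ depends only on $n$. If $\widehat u$ is supported where $|\xi|\leq\lambda$, only bandwidths up to $C\lambda$ are needed.
\end{corollary}

No regularity is required of the family or of the measure, and the right-hand side of \eqref{testineq} is the integral of a power of an explicit determinant. When $t\in\R^m$ and $U_t=U_{A(t)}$, the size of this integral is decided by a local curvature condition. For a linear map $Q:\R^m\to\Sym$ and an invertible real $n\times n$ matrix $S$, let $Q_\ell:=Q(e_\ell)$ and
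\begin{equation}\label{vdef}
V_Q(S):=\Big(\det\big[\langle S^TQ_\ell S,\,S^TQ_{\ell'}S\rangle\big]_{\ell,\ell'=1}^m\Big)^{\frac12},
\qquad \kappa(Q):=\inf_{|\det S|=1}V_Q(S).
\end{equation}
The map $Q$ is called nondegenerate when $\kappa(Q)>0$ and degenerate otherwise. Nondegeneracy is semistability under $\mathrm{SL}_n\times\mathrm{SL}_m$, which is the condition for the associated quadratic manifold to be well curved \cite{oberlincond,dmv}. Below, $A'(t):\R^m\to\Sym$ is the derivative of $A$ at $t$.

\begin{theorem}\label{curv}
Let $n,m\geq1$, and suppose that
\begin{equation}\label{admissible}
\frac{2m}{q}+\frac nr=\frac n2,\qquad 2<r\leq 2+\frac{2m}{n}.
\end{equation}
\begin{enumerate}
\item Let $A:\R^m\to\Sym$ be a polynomial map of degree at most $d\geq1$, and let $w\geq0$ be locally integrable. The best constant $\mathcal C$ in
\begin{equation}\label{weighted}
\int_{\R^m}\|U_{A(t)}u\|_r^q\,w(t)\,dt\leq\mathcal C\,\|u\|_2^q
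\end{equation}
satisfies $c\,\|w/\kappa(A')\|_\infty\leq\mathcal C\leq Cd^m\|w/\kappa(A')\|_\infty$, where $0/0:=0$ and the positive constants $c,C$ depend only on $n,m,r$.
\item If $A$ is smooth near $t_*$ and $A'(t_*)$ is nondegenerate, there is a neighborhood $\Omega$ of $t_*$ such that, for every $\epsilon>0$,
\begin{equation}\label{sobolev}
\|U_{A(t)}u\|_{L^q(\Omega;L^r(\R^n))}\leq C_\epsilon\|u\|_{H^\epsilon}.
\end{equation}
\item If $A$ is smooth near $t_*$ and $A'(t_*)$ is degenerate, there is an $\epsilon>0$, depending only on $A'(t_*)$ and $r$, for which \eqref{sobolev} fails on every neighborhood of $t_*$.
\end{enumerate}
\end{theorem}

In particular, a linear map $Q$ satisfies the scale-invariant Strichartz inequalities in the range \eqref{admissible} exactly when it is nondegenerate.

The degenerate linear case also has a complete answer. Given an orthogonal matrix $O$, form the matrix whose rows are indexed by $\ell\in\{1,\ldots,m\}$, whose columns are indexed by pairs $i\leq j$, and whose entries are $(O^TQ_\ell O)_{ij}$. For each set $\I$ of $m$ such pairs, let $p_\I(O)$ be the corresponding minor and let $\wt\I:=\sum_{(i,j)\in\I}(e_i+e_j)$. Let $N_O(Q)$ be the convex hull of the orthants $\wt\I+[0,\infty)^n$ for which $p_\I(O)\neq0$, and set
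\begin{equation}\label{betadef}
\beta(Q):=\min\{\beta\ :\ (\beta,\ldots,\beta)\in N_O(Q)\text{ for every }O\}.
\end{equation}
Only finitely many polyhedra occur, so $\beta(Q)$ is rational when $Q$ is injective. Otherwise they are all empty and $\beta(Q):=\infty$.

\begin{theorem}\label{linear}
Let $Q:\R^m\to\Sym$ be any linear map, and let $r\geq2$ and $2r\leq q<\infty$. The inequality
\begin{equation}\label{linineq}
\|U_{Q(t)}u\|_{L^q(\R^m;L^r(\R^n))}\leq C\|u\|_2
\end{equation}
holds for all $u$ with $\widehat u$ supported in the unit ball if and only if $q(\frac12-\frac1r)\geq\beta(Q)$. Moreover $\beta(Q)\geq2m/n$, with equality exactly when $Q$ is nondegenerate.
\end{theorem}

For comparison, the usual $TT^*$ argument proves a scale-invariant inequality for linear $Q$ when $|\det Q(t)|^{-m/n}$ belongs to weak $L^1(\R^m)$, and this requirement is the same for every admissible pair $(q,r)$. It fails for the traceless matrices when $n\geq3$, since then $m>n$ and the determinant has simple real zeros. It also fails for the forms $a^ib^j-a^jb^i$ on $\R^k\times\R^k$ with $k\geq3$ odd, whose determinant is identically zero. Both systems are nondegenerate by Proposition \ref{irred}.

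The hypothesis $q\geq2r$ is a limitation of the method, and it is not claimed to be optimal. In particular, the diagonal case $q=r$, which is the Tomas--Stein inequality proper, is not proved here.

\subsection{Summary and outline}

The proof has three ingredients. The first is that the Wigner function of $u$ lies in $L^2$ and is transported linearly by metaplectic operators. By the Hausdorff--Young inequality, $\|Uu\|_r^2$ is therefore bounded by a \emph{positive} Radon-like transform of a power of this function. The passage from $u$ to $u\otimes\overline u$ at this step is the source of the restriction $q\geq2r$. When $r=2+2m/n$, the exponents which arise are precisely the best-possible exponents $p_b,q_b$ of \cite{curvature}.

Each half of this step has precedents. Lieb \cite{liebradar} used Hausdorff--Young to bound Wigner functions, and a mixed norm is read as a norm of a tensor product in \cite{bbch,carneiro}. The link between Schr\"odinger and kinetic transport estimates is well known \cite{cp,bbgl}, but rigorous implications have usually run from the quantum inequality to the classical one \cite{flls,sabin}. See \cite{bgno,bkno} for Wigner functions in weighted extension problems and for the limits of that approach.

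The second ingredient is the visibility lemma of Guth \cite{guth}, as developed by Zhang \cite{zhang} and formulated by Gressman \cite{testing}. It is recorded in Section \ref{vissec} and is the only deep result used. It attaches an ellipsoid to each point of phase space. Section \ref{sympsec} shows that, as far as Lagrangian planes are concerned, each ellipsoid can be replaced by a Gaussian, and Section \ref{domsec} then proves Theorem \ref{dom}. The closest statements known to me are Lieb's theorem on a single Gaussian kernel \cite{liebgauss} and the Gaussian optimality of entropic uncertainty relations \cite{bsw,dpt}. The former does not allow integration over a family of operators, and the latter concerns Shannon entropy, which corresponds to the limit $r\to2$.

The third ingredient, in Section \ref{suffsec}, bounds the Gaussian integral in \eqref{testineq} by the volume of an algebraic subvariety of the Lagrangian Grassmannian. This short argument does the work of the geometric differential inequalities of \cite{curvature}, which likewise rest on B\'ezout's theorem. The treatment of Newton polyhedra in Section \ref{newtonsec} follows Lemma 1 of that paper. Section \ref{necsec} contains the Knapp examples, and Section \ref{smoothsec} treats smooth families by polynomial approximation.

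\section{Notation and results from \cite{testing}}
\subsection{Wigner functions and Gaussians}\label{wignersec}

The notation $a\lesssim b$ allows a constant depending on $n,m,q,r$, and in Sections \ref{necsec} and \ref{smoothsec} also on whatever else has been fixed. Points of $\R^{2n}$ are written $z=(x,\xi)$, and $J(x,\xi):=(\xi,-x)$. A matrix $\sigma$ is symplectic when $\sigma^TJ\sigma=J$. The diagonal blocks of a symmetric $2n\times2n$ matrix $M$ are denoted $M_{xx}$ and $M_{\xi\xi}$.

The facts about Wigner functions used below may be found in Chapters 1 and 4 of Folland \cite{folland}. For $u\in L^2(\R^n)$, the function
\begin{equation}\label{wigner}
\begin{split}
W_u(x,\xi)&:=\int u(x+\tfrac y2)\overline{u(x-\tfrac y2)}\,e^{-2\pi iy\cdot\xi}\,dy\\
&\phantom{:}=\int\widehat u(\xi+\tfrac\eta2)\overline{\widehat u(\xi-\tfrac\eta2)}\,e^{2\pi ix\cdot\eta}\,d\eta
\end{split}
\end{equation}
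is continuous and satisfies $\|W_u\|_2=\|u\|_2^2$. A metaplectic operator is a unitary operator $U$ for which there is a symplectic matrix $\sigma_U$ with $W_{Uu}=W_u\circ\sigma_U$ for all $u$. For $U_A$, one has $\sigma_{U_A}(x,\xi)=(x+A\xi,\xi)$. Define the $2n\times n$ matrix $\iota_U$ by $\iota_U\xi:=\sigma_U(0,\xi)$. It is injective and satisfies $\iota_U^TJ\iota_U=0$, so its range is Lagrangian.

The Gaussian \eqref{gaussdef} has Wigner function $2^ne^{-2\pi\Gamma z\cdot z}$, where
\begin{equation}\label{gamma}
\Gamma z\cdot z=|P(x+X\xi)|^2+|P^{-1}\xi|^2 .
\end{equation}
Every positive definite symplectic matrix $\Gamma$ has this form for exactly one pair $(P,X)$, so Gaussians will be identified with such matrices. Note that $\Gamma_{xx}=P^2$. Set
\[ h(\Gamma,U):=\det(\iota_U^T\Gamma\iota_U)^{-1/2}. \]
Integrating $W_{Ug}$ in $\xi$ shows that $|Ug|^2$ is a Gaussian probability density with maximum $2^{n/2}h(\Gamma,U)$. Hence
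\begin{equation}\label{gaussnorm}
\|Ug\|_r^r=(2/r)^{n/2}\big(2^{n/2}h(\Gamma,U)\big)^{\frac r2-1}.
\end{equation}
For $U=U_A$, substituting $\xi=P\zeta$ and $x=A\xi$ in \eqref{gamma} gives
\begin{equation}\label{hformula}
h(\Gamma,U_A)=\det P\,\det(I+B^2)^{-1/2},\qquad B:=P(A+X)P.
\end{equation}

\subsection{The visibility lemma}\label{vissec}

The following is Lemma 1 of \cite{testing}. Its norms have been written as determinants by means of Proposition 1 of the same paper.

\begin{lemma}[Gressman \cite{testing}]\label{vis}
Let $R$ be a positive integer and let $\psi\geq0$ be Borel and integrable on $\Box_R:=[-R,R)^N$. There are a Borel field $\omega$ of $N\times N$ matrices with $|\det\omega|=1$ and a Borel function $\widetilde\psi\geq0$, equal to $\psi$ almost everywhere, such that every polynomial map $\pi:\R^N\to\R^k$ with $1\leq k\leq N$ satisfies
\[ \int_{\Sigma_\pi\cap\Box_R}\widetilde\psi^{\frac{N-k}N}\left(\frac{\det(D\pi\,\omega\omega^TD\pi^T)}{\det(D\pi\,D\pi^T)}\right)^{\frac12}d\mathcal H^{N-k}\leq C_N(\deg\pi)\|\psi\|_1^{\frac{N-k}N}. \]
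Here $\Sigma_\pi$ is the set where $\pi=0$ and $D\pi$ has rank $k$, and $\deg\pi$ is the product of the degrees of the components of $\pi$.
\end{lemma}

Only affine $\pi$ will be needed, and it is convenient to express the conclusion in terms of a metric.

\begin{proposition}\label{metric}
Let $\psi\geq0$ be Borel and integrable on $\R^N$. There is a Borel field $M$ of positive semidefinite $N\times N$ matrices such that $\sqrt{\det M}=\psi$ almost everywhere and
\begin{equation}\label{planes}
\int_{\R^j}\sqrt{\det\big(L^TM(z_0+Ls)L\big)}\,ds\leq C_N'\|\psi\|_1^{j/N}
\end{equation}
for every $1\leq j<N$, every $z_0\in\R^N$, and every $N\times j$ matrix $L$.
\end{proposition}

\begin{proof}
First suppose that $\psi$ is supported in $\Box_R$, and let $M:=\widetilde\psi^{2/N}(\omega\omega^T)^{-1}$ there and $M:=0$ elsewhere. The integrand in \eqref{planes} vanishes if $L$ is not injective. Otherwise a change of variables in $s$ makes the columns of $L$ orthonormal. Let $\Pi$ be an $(N-j)\times N$ matrix with orthonormal rows and $\Pi L=0$. Jacobi's identity for complementary minors gives
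\[ \det\big(L^T(\omega\omega^T)^{-1}L\big)=\det(\Pi\omega\omega^T\Pi^T), \]
so \eqref{planes} is Lemma \ref{vis} for $\pi(z)=\Pi(z-z_0)$.

In general, choose integers $0=R_0<R_1<\cdots$ so that the integral of $\psi$ outside $\Box_{R_k}$ is at most $2^{-k}\|\psi\|_1$. On each shell $\Box_{R_{k+1}}\setminus\Box_{R_k}$, use the field belonging to the restriction of $\psi$ to that shell. The resulting bounds sum because $\sum_k2^{-kj/N}<\infty$.
\end{proof}

\section{Linear and symplectic algebra}
\subsection{Replacing an ellipsoid by a Gaussian}\label{sympsec}

An ellipsoid of unit volume in $\R^{2n}$ need not correspond to any Gaussian. The next lemma shows that there is always a Gaussian whose sections by all Lagrangian planes are at least as large.

\begin{lemma}\label{symp}
To each positive definite $2n\times2n$ matrix $M$ one can assign a positive definite symplectic matrix $\Gamma(M)$, depending continuously on $M$, such that
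\begin{equation}\label{section}
\sqrt{\det(\iota_U^TM\iota_U)}\;h(\Gamma(M),U)\geq(\det M)^{1/4}
\end{equation}
for every metaplectic operator $U$, and such that
\begin{equation}\label{block}
\Gamma(M)_{xx}\leq\tfrac12\big(M_{xx}+(M^{-1})_{\xi\xi}\big).
\end{equation}
\end{lemma}

\begin{proof}
By Williamson's theorem \cite{williamson}, $M=\sigma^T\diag(\Lambda,\Lambda)\sigma$, where $\sigma$ is symplectic and $\Lambda$ is a positive diagonal $n\times n$ matrix. Let $\Gamma(M):=\sigma^T\sigma$. Since $\sigma^{-T}J=J\sigma$,
\[ J^TM^{-1}J=\sigma^T\diag(\Lambda^{-1},\Lambda^{-1})\sigma . \]
Thus $\Gamma(M)$ solves $\Gamma M^{-1}\Gamma=J^TM^{-1}J$. The unique positive definite solution of this equation is
\[ M^{1/2}\big(M^{-1/2}J^TM^{-1}JM^{-1/2}\big)^{1/2}M^{1/2}, \]
which proves continuity. The inequality $I\leq\frac12(\Lambda+\Lambda^{-1})$ gives $\Gamma(M)\leq\frac12(M+J^TM^{-1}J)$, and the $xx$ block of this is \eqref{block}.

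The left-hand side of \eqref{section} is unchanged when $\iota_U$ is multiplied on the right by an invertible matrix. It may therefore be assumed that $\sigma\iota_U=\binom ab$ has orthonormal columns, in which case $h(\Gamma(M),U)=1$. The range is Lagrangian, so $a^Tb=b^Ta$, and hence $v:=a+ib$ is unitary. With $H:=v^*\Lambda v$,
\[ \iota_U^TM\iota_U=a^T\Lambda a+b^T\Lambda b=\tfrac12(H+\overline H). \]
The function $\log\det$ is concave on positive definite Hermitian matrices, so the determinant of this matrix is at least $\det H=\det\Lambda=(\det M)^{1/2}$.
\end{proof}

\subsection{Newton polyhedra and nondegeneracy}\label{newtonsec}

Every invertible matrix can be written as $S=O\diag(s)O'$ with $O,O'$ orthogonal and $s\in(0,\infty)^n$. By the Cauchy--Binet formula,
\begin{equation}\label{binet}
V_Q(S)^2=\sum_\I c_\I\,p_\I(O)^2s^{2\wt\I},
\end{equation}
where $c_\I$ is $2$ raised to the number of off-diagonal pairs in $\I$. The entries of each $\wt\I$ sum to $2m$. Consequently $\beta(Q)\geq2m/n$, and $V_Q$ is homogeneous of degree $2m$, so that
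\begin{equation}\label{homog}
V_Q(S)\geq\kappa(Q)|\det S|^{2m/n}
\end{equation}
for every invertible $S$.

\begin{lemma}\label{newton}
Let $Q:\R^m\to\Sym$ be linear and let $\beta$ be a real number.
\begin{enumerate}
\item If $\beta\geq\beta(Q)$, there is a $c>0$ such that $V_{Q'}(S)\geq c|\det S|^\beta$ whenever $\|S\|\leq1$ and $Q'$ is sufficiently close to $Q$.
\item If $\beta<\beta(Q)$, there are an orthogonal matrix $O$, a vector $a\in[0,\frac14]^n$, and constants $C,\delta>0$ such that $S_\lambda:=O\diag(\lambda^{-a_1},\ldots,\lambda^{-a_n})$ satisfies $V_Q(S_\lambda)\leq C\lambda^{-\delta}|\det S_\lambda|^\beta$ for all $\lambda\geq1$.
\item $Q$ is nondegenerate if and only if $\beta(Q)=2m/n$. In that case $\kappa$ is bounded below by a positive constant near $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\beta\geq\beta(Q)$ and fix $O_0$. There is a convex combination $\sum\theta_\I\wt\I$, involving only sets with $p_\I(O_0)\neq0$, all of whose entries are at most $\beta$. For $s\in(0,1]^n$, the largest of the corresponding monomials $s^{\wt\I}$ is at least $s^{\sum\theta_\I\wt\I}\geq(s_1\cdots s_n)^\beta$. The same minors stay bounded away from zero when $(O,Q')$ is close to $(O_0,Q)$. By \eqref{binet} and compactness of the orthogonal group, the first assertion follows.

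Suppose $\beta<\beta(Q)$. If $Q$ is not injective, then $V_Q\equiv0$ and there is nothing to prove. Otherwise $(\beta,\ldots,\beta)$ lies outside some $N_O(Q)$, and it is strictly separated from this polyhedron by a linear functional $a$. The entries of $a$ are nonnegative because the polyhedron is a union of orthants, and they may be scaled to be at most $\frac14$. Thus there is a $\delta>0$ with $a\cdot\wt\I\geq\beta\sum a_i+\delta$ whenever $p_\I(O)\neq0$. Now \eqref{binet} gives the second assertion.

The third follows from the first two with $\beta=2m/n$, since $V_Q(S)|\det S|^{-2m/n}$ is unchanged by scalar multiplication of $S$.
\end{proof}

The following special case of the Kempf--Ness criterion \cite{kn} supplies examples.

\begin{proposition}\label{irred}
If $Q$ is injective and its range is invariant under conjugation by an irreducible subgroup of $\mathrm O(n)$, then $Q$ is nondegenerate.
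\end{proposition}

\begin{proof}
A linear change of variables in $t$ multiplies $V_Q$ by a constant, so the $Q_\ell$ may be assumed orthonormal. The symmetric matrix $\sum_\ell Q_\ell^2$ commutes with the subgroup and has trace $m$, so it equals $\frac mnI$. Evaluating \eqref{binet} and its first derivatives at $s=(1,\ldots,1)$ gives
\[ \sum_\I c_\I p_\I(O)^2=1,\qquad \sum_\I c_\I p_\I(O)^2(\wt\I)_i=2\sum_\ell(O^TQ_\ell^2O)_{ii}=\frac{2m}n . \]
Hence $\beta(Q)=2m/n$.
\end{proof}

\section{Domination by Gaussians}\label{domsec}
\subsection{The general case}

For a Borel function $F\geq0$ on $\R^{2n}$, a metaplectic operator $U$, and $2\leq r<\infty$, define
\[ \mathcal R_U(F):=\int_{\R^n}\left(\int_{\R^n}F(\sigma_U(x,\xi))^{r'}\,d\xi\right)^{r-1}dx, \]
where $r'$ is the dual exponent. Let $v:=Uu$. For almost every $x$, the function $y\mapsto v(x+\frac y2)\overline{v(x-\frac y2)}$ belongs to $L^2$ and has Fourier transform $W_u(\sigma_U(x,\cdot))$. The Hausdorff--Young inequality therefore gives
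\begin{equation}\label{hy}
\|Uu\|_r^{2r}=\iint\big|v(x+\tfrac y2)v(x-\tfrac y2)\big|^r\,dy\,dx\leq\mathcal R_U(|W_u|).
\end{equation}

\begin{proposition}\label{slice}
Let $M$ be a Borel field of positive semidefinite matrices with $\sqrt{\det M}\geq F^2$ almost everywhere, and set $j(z):=\sqrt{\det(\iota_U^TM(z)\iota_U)}$. Suppose that, for every $x$,
\begin{equation}\label{fiber}
\int_{\R^n}(j\,\chi_{\{F>0\}})(\sigma_U(x,\xi))\,d\xi\leq K .
\end{equation}
Then
\[ \mathcal R_U(F)\leq K^{r-2}\int_{\{F>0\}}h(\Gamma(M(z)),U)^{r-2}F(z)^2\,dz . \]
\end{proposition}

\begin{proof}
At almost every point where $F>0$, the matrix $M$ is positive definite. Writing $h:=h(\Gamma(M),U)$, inequality \eqref{section} gives $F\leq hj$ at such points, and so
\[ F^{r'}=F^{\frac2{r-1}}F^{\frac{r-2}{r-1}}\leq\big(F^2h^{r-2}\big)^{\frac1{r-1}}\,j^{\frac{r-2}{r-1}} . \]
For almost every $x$, this holds at $\sigma_U(x,\xi)$ for almost every $\xi$ with $F(\sigma_U(x,\xi))>0$. Apply H\"older's inequality in $\xi$, use \eqref{fiber}, and integrate in $x$. The conclusion follows because $\sigma_U$ preserves Lebesgue measure.
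\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{dom}]
Let $F:=|W_u|$, so that $F^2\,dz$ is a probability measure. Let $M$ be the field given by Proposition \ref{metric} for $\psi=F^2$, and let $\mu$ be the image of $F^2\,dz$ under $z\mapsto\Gamma(M(z))$. Neither depends on $U$ or $r$. Since $\sigma_U(x,\xi)=\sigma_U(x,0)+\iota_U\xi$, inequality \eqref{planes} gives \eqref{fiber} for every $U$, with $K$ depending only on $n$. By \eqref{hy} and Proposition \ref{slice},
\begin{equation}\label{hdom}
\|Uu\|_r^{2r}\leq K^{r-2}\int h(\Gamma,U)^{r-2}\,d\mu(\Gamma).
\end{equation}
By \eqref{gaussnorm}, $h(\Gamma,U)^{r-2}\leq(r/2)^n\|Ug\|_r^{2r}$. Taking $2r$-th roots yields \eqref{domineq} with a constant independent of $r$.
\end{proof}

\subsection{Control of the bandwidth}

By \eqref{block}, a bound on the bandwidth requires $M$ to be small in the $x$ directions and large in the $\xi$ directions. The first property will be arranged by discarding part of phase space, and the second by enlarging $M$.

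\begin{proof}[Proof of the second assertion of Theorem \ref{dom}]
Dilations are metaplectic and rescale bandwidths, so it suffices to take $\lambda=1$. In this proof all constants depend only on $n$. By \eqref{wigner}, $W_u$ vanishes for $|\xi|>1$, and its Fourier transform in $x$ is supported in the ball of radius $2$. Hence $W_u$ is reproduced by convolution in $x$ with a fixed Schwartz function $\varphi$. The function
\[ F_0(x,\xi):=\sup_{x'\in[0,1]^n}|W_u(x-x',\xi)| \]
is then bounded by the convolution in $x$ of $|W_u|$ with the integrable function $\sup_{x'\in[0,1]^n}|\varphi(\cdot-x')|$. Thus $\|F_0\|_2\lesssim1$.

Let $M_0$ be the field given by Proposition \ref{metric} for $\psi=F_0^2$. For a constant $K_0$, let $G$ be the set of points at which every diagonal entry of $(M_0)_{xx}$ is at most $K_0^2$. Apply \eqref{planes} with $j=1$ to lines parallel to the $i$-th $x$ axis. On each such line, the set where the $i$-th entry exceeds $K_0^2$ has measure $\lesssim K_0^{-1}$. By Fubini's theorem, $K_0$ may be fixed so that $G$ contains at least half of every cube $(x+[0,1]^n)\times\{\xi\}$.

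Let $F:=F_0\chi_G$. Since $|W_u(x,\xi)|\leq F_0(x+x',\xi)$ for all $x'\in[0,1]^n$,
\[ |W_u(x,\xi)|^{r'}\leq2\int_{[0,1]^n}F(x+x',\xi)^{r'}\,dx' . \]
The functional $\mathcal R_U$ is invariant under all translations of $\R^{2n}$. Minkowski's inequality in $L^{r-1}$ and \eqref{hy} therefore give
\begin{equation}\label{good}
\|Uu\|_r^{2r}\leq2^{r-1}\mathcal R_U(F).
\end{equation}

Now let $M:=M_0+\Xi$, where $\Xi z\cdot z:=|\xi|^2$. Then $\sqrt{\det M}\geq F^2$ almost everywhere. To verify \eqref{fiber}, parametrize the plane by $s\mapsto z_0+Ls$, where $L$ is $\iota_U$ composed with a rotation chosen so that $L^T\Xi L=\diag(d_1^2,\ldots,d_n^2)$ with $d_i\geq0$. The $\xi$ components of the columns of $L$ are orthogonal and have lengths $d_i$. Since $F$ vanishes for $|\xi|>1$, the set of $s$ where $F>0$ lies in a product of intervals of lengths $2/d_i$, the interval being $\R$ when $d_i=0$. Expanding the determinant in principal minors gives
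\[ \sqrt{\det(L^TML)}\leq\sum_{E\subset\{1,\ldots,n\}}\sqrt{\det(L_E^TM_0L_E)}\,\prod_{i\notin E}d_i, \]
where $L_E$ consists of the columns of $L$ indexed by $E$ and the empty determinant is $1$. In each nonzero term, integrate first in the variables indexed by $E$, using \eqref{planes}, and then in the remaining variables over their intervals. Each term contributes $\lesssim1$, which proves \eqref{fiber} with $K\lesssim1$.

By \eqref{good} and Proposition \ref{slice}, inequality \eqref{hdom} holds, with its right-hand side multiplied by $2^{r-1}$, for the image of $F^2\,dz$ under $\Gamma(M(\cdot))$. This measure has mass $\lesssim1$, and its mass is positive by the case $r=2$, so it may be normalized.

Finally, $M_{xx}=(M_0)_{xx}\leq nK_0^2I$ on $G$. Wherever $M$ is invertible, $M\geq\Xi$ implies
\[ (M^{-1})_{\xi\xi}\,\eta\cdot\eta=\sup_{z\neq0}\frac{(\eta\cdot\xi)^2}{Mz\cdot z}\leq|\eta|^2 . \]
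By \eqref{block}, all the Gaussians involved have $\|P\|^2\leq\frac12(nK_0^2+1)$.
\end{proof}

\section{Sufficiency of the curvature conditions}\label{suffsec}
\subsection{A volume bound}

\begin{lemma}\label{volume}
Let $A:\R^m\to\Sym$ be a polynomial map of degree at most $d\geq1$, and let $\Gamma$ be the Gaussian with parameters $(P,X)$. There are invertible matrices $S(t)$, continuous in $t$, such that $\|S(t)\|\leq\|P\|$, $\det S(t)=h(\Gamma,U_{A(t)})$, and
\[ \int_{\R^m}V_{A'(t)}(S(t))\,dt\leq\binom{2n^2}{m}(2nd)^m . \]
\end{lemma}

\begin{proof}
Let $B(t):=P(A(t)+X)P$ and $S(t):=P(I+B(t)^2)^{-1/2}$. The first two properties follow from \eqref{hformula}. Consider the Cayley transform
\[ Z(t):=(B(t)-i)(B(t)+i)^{-1}=I-2i(B(t)+i)^{-1}, \]
a unitary matrix, regarded as a point of $\R^{2n^2}$. One has $(B+i)^{-1}=Y(I+B^2)^{-1/2}$ for a unitary matrix $Y$ commuting with $B$. Therefore
\[ \partial_\ell Z=2i(B+i)^{-1}P(\partial_\ell A)P(B+i)^{-1}=2i\,Y\big(S^T(\partial_\ell A)S\big)Y . \]
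Multiplication by unitary matrices preserves Hilbert--Schmidt inner products, so the $m$-dimensional Jacobian of $Z$ equals $2^mV_{A'(t)}(S(t))$.

This Jacobian is at most the sum of the absolute values of the $\binom{2n^2}m$ minors obtained by selecting $m$ real coordinates of $Z$. Each coordinate takes values in $[-1,1]$. Since $Z=(B-i)^2(I+B^2)^{-1}$, each is also a ratio of real polynomials of degree at most $2nd$ with the nonvanishing denominator $\det(I+B^2)$. By B\'ezout's theorem \cite{fulton}, any $m$ coordinates take a prescribed value nondegenerately at no more than $(2nd)^m$ points. The area formula then bounds the integral of the absolute value of each minor by $2^m(2nd)^m$.
\end{proof}

\subsection{Proof of sufficiency in the polynomial case}

Write $\beta:=q(\frac12-\frac1r)$. By \eqref{gaussnorm}, $\|Ug\|_r^q$ is comparable to $h(\Gamma,U)^\beta$.

Under \eqref{admissible} one has $\beta=2m/n$, and the condition $r\leq2+2m/n$ is the same as $q\geq2r$. By \eqref{homog} and Lemma \ref{volume}, every Gaussian satisfies
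\begin{equation}\label{critical}
\int_{\R^m}h(\Gamma,U_{A(t)})^{2m/n}\,\kappa(A'(t))\,dt\leq\int_{\R^m}V_{A'(t)}(S(t))\,dt\lesssim d^m .
\end{equation}
Corollary \ref{test} with $d\nu=w\,dt$ now gives the upper bound in part 1 of Theorem \ref{curv}.

For Theorem \ref{linear}, suppose that $\beta\geq\beta(Q)$. By Corollary \ref{test}, only Gaussians with $\|P\|\lesssim1$ need be tested, and for these $\|S(t)\|\lesssim1$. Part 1 of Lemma \ref{newton} and the homogeneity of $V_Q$ give
\[ h(\Gamma,U_{Q(t)})^\beta=(\det S(t))^\beta\leq C_{Q,\beta}\,V_Q(S(t)). \]
Lemma \ref{volume} with $d=1$ then proves \eqref{linineq}. The last sentence of Theorem \ref{linear} was established in Section \ref{newtonsec}.

\section{Necessity of the curvature conditions}\label{necsec}

Let $\mathbb B$ be the unit ball of $\R^n$. Given $A_0\in\Sym$ and an invertible matrix $S$, define $u_S$ by
\[ \widehat{u_S}(\xi):=|\det S|^{-1/2}e^{-\pi iA_0\xi\cdot\xi}\,\chi_{\mathbb B}(S^{-1}\xi). \]
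Then $\|u_S\|_2^2=|\mathbb B|$, the support of $\widehat{u_S}$ lies where $|\xi|\leq\|S\|$, and
\[ U_Au_S(x)=|\det S|^{1/2}\int_{\mathbb B}e^{2\pi iS^Tx\cdot\zeta+\pi iS^T(A-A_0)S\zeta\cdot\zeta}\,d\zeta . \]
The phase has magnitude less than $\pi/3$ when $|S^Tx|$ and $\|S^T(A-A_0)S\|$ are both at most $\frac1{10}$. With $\beta=q(\frac12-\frac1r)$ as before, it follows that
\begin{equation}\label{knapp}
\|U_Au_S\|_r^q\gtrsim|\det S|^\beta\quad\text{whenever}\quad\|S^T(A-A_0)S\|\leq\tfrac1{10}.
\end{equation}
For linear $Q$, let
\[ T_Q(S):=\{\tau\in\R^m\ :\ \|S^TQ(\tau)S\|_{\mathrm{HS}}\leq\tfrac1{20}\}. \]
Its measure is $c_m/V_Q(S)$, and is infinite when $V_Q(S)=0$.

\emph{Theorem \ref{linear}.} If \eqref{linineq} holds, then \eqref{knapp} with $A_0=0$ gives $|\det S|^\beta\lesssim V_Q(S)$ whenever $\|S\|\leq1$. By part 2 of Lemma \ref{newton}, this forces $\beta\geq\beta(Q)$.

\emph{The lower bound in part 1 of Theorem \ref{curv}.} Let $t_0$ be a Lebesgue point of $w$, and set $A_0:=A(t_0)$ and $Q:=A'(t_0)$. Fix $S$ with $|\det S|=1$, and let $T$ be the intersection of $T_Q(S)$ with any ball centered at the origin. Uniformly for $\tau\in T$,
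\[ \lambda^2S^T\big(A(t_0+\lambda^{-2}\tau)-A_0\big)S\longrightarrow S^TQ(\tau)S\quad\text{as }\lambda\to\infty . \]
Testing \eqref{weighted} on $u_{\lambda S}$ therefore gives, for large $\lambda$,
\[ \mathcal C\gtrsim\lambda^{2m}\int_{t_0+\lambda^{-2}T}w\,dt, \]
with a constant depending only on $n,m,r$. The right-hand side tends to $w(t_0)|T|$. If $\mathcal C$ is finite, enlarging the ball gives $w(t_0)\lesssim\mathcal C\,V_Q(S)$, and the infimum over $S$ gives $w(t_0)\lesssim\mathcal C\,\kappa(A'(t_0))$.

\emph{Part 3 of Theorem \ref{curv}.} Let $A_0:=A(t_*)$ and $Q:=A'(t_*)$, and recall that $\beta=2m/n$. Suppose first that $Q$ is injective. Take $S_\lambda$ and $\delta$ from part 2 of Lemma \ref{newton}, and let $S:=\lambda S_\lambda$. The singular values of $S$ lie in $[\lambda^{3/4},\lambda]$, so every $\tau\in T_Q(S)$ has $|\tau|\lesssim\lambda^{-3/2}$. For such $\tau$,
\[ \big\|S^T\big(A(t_*+\tau)-A_0-Q(\tau)\big)S\big\|\lesssim\lambda^2|\tau|^2\lesssim\lambda^{-1}. \]
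Hence, for large $\lambda$, the set $t_*+T_Q(S)$ lies in $\Omega$ and \eqref{knapp} applies on all of it. Since $\|u_S\|_{H^\epsilon}\lesssim\lambda^\epsilon$, inequality \eqref{sobolev} would imply
\[ \lambda^{q\epsilon}\gtrsim\frac{|\det S|^{2m/n}}{V_Q(S)}=\frac{|\det S_\lambda|^{2m/n}}{V_Q(S_\lambda)}\gtrsim\lambda^\delta, \]
which is false for $\epsilon<\delta/q$.

If $Q$ is not injective, take $S:=\lambda I$. For a small constant $c>0$, \eqref{knapp} applies at $t_*+\tau'+\tau''$ whenever $\tau'\in\ker Q$, $\tau''\perp\ker Q$, $|\tau'|\leq c\lambda^{-1}$, and $|\tau''|\leq c\lambda^{-2}$. This set has measure $\gtrsim\lambda^{1-2m}$, so \eqref{sobolev} fails for $\epsilon<1/q$.

\section{Nonpolynomial families}\label{smoothsec}

It remains to prove part 2 of Theorem \ref{curv}. By Lemma \ref{newton}, $A'(t_*)$ has an open neighborhood $\mathcal V$ on which $\kappa$ is bounded below by a positive constant. Let $\Omega$ be a closed cube centered at $t_*$ with $A'(\Omega)\subset\mathcal V$. Fix $\delta>0$ and an integer $d\geq2/\delta$.

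For large $\lambda$, divide $\Omega$ into $\lesssim\lambda^{m\delta}$ cubes of side at most $\lambda^{-\delta}$. On each cube, let $\widetilde A$ be the Taylor polynomial of $A$ of degree $d$ at the center. Then $A-\widetilde A$ and its first derivatives are $O(\lambda^{-2})$ on that cube. In particular $\widetilde A'\in\mathcal V$ there once $\lambda$ is large enough.

Let $\Gamma$ be a Gaussian with $\|P\|\lesssim\lambda$, and let $B$ and $\widetilde B$ be the matrices in \eqref{hformula} belonging to $A(t)$ and $\widetilde A(t)$. Then $\|B-\widetilde B\|\lesssim1$ on the cube, so the quadratic forms $|\zeta|^2+|B\zeta|^2$ and $|\zeta|^2+|\widetilde B\zeta|^2$ are comparable. Consequently $h(\Gamma,U_{A(t)})$ and $h(\Gamma,U_{\widetilde A(t)})$ are comparable. Applying \eqref{critical} to each $\widetilde A$ and summing over the cubes gives
\[ \int_\Omega h(\Gamma,U_{A(t)})^{2m/n}\,dt\lesssim\lambda^{m\delta}. \]
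By Corollary \ref{test},
\[ \|U_{A(t)}u\|_{L^q(\Omega;L^r(\R^n))}\lesssim\lambda^{m\delta/q}\|u\|_2 \]
whenever $\widehat u$ is supported where $|\xi|\leq\lambda$. Summing over dyadic frequency shells yields \eqref{sobolev} for every $\epsilon>m\delta/q$. Since $\delta$ is arbitrary and $\Omega$ does not depend on it, the proof of Theorem \ref{curv} is complete. \qed

\begin{thebibliography}{99}

\bibitem{bbch} J.~Bennett, N.~Bez, A.~Carbery, and D.~Hundertmark, \emph{Heat-flow monotonicity of Strichartz norms}, Anal. PDE \textbf{2} (2009).

\bibitem{bbgl} J.~Bennett, N.~Bez, S.~Guti\'errez, and S.~Lee, \emph{On the Strichartz estimates for the kinetic transport equation}, Comm. Partial Differential Equations \textbf{39} (2014).

\bibitem{bgno} J.~Bennett, S.~Guti\'errez, S.~Nakamura, and I.~Oliveira, \emph{A phase-space approach to weighted Fourier extension inequalities}, arXiv preprint (2024).

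\bibitem{bkno} J.~Bennett, V.~Kova\v{c}, S.~Nakamura, and I.~Oliveira, \emph{Rectangles, triangles and Schr\"odinger waves}, arXiv:2606.30178.

\bibitem{bsw} M.~Berta, D.~Sutter, and M.~Walter, \emph{Quantum Brascamp--Lieb dualities}, Comm. Math. Phys. \textbf{401} (2023).

\bibitem{clmp} Z.~Cao, J.~Li, C.~Miao, and Y.~Pang, \emph{Weighted $L^2$ restriction and comparison of nondegeneracy conditions for quadratic manifolds of arbitrary codimensions}, arXiv:2506.18657.

\bibitem{carneiro} E.~Carneiro, \emph{A sharp inequality for the Strichartz norm}, Int. Math. Res. Not. (2009).

\bibitem{cp} F.~Castella and B.~Perthame, \emph{Estimations de Strichartz pour les \'equations de transport cin\'etique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{322} (1996).

\bibitem{christ} M.~Christ, \emph{Restriction of the Fourier transform to submanifolds of low codimension}, Ph.D. thesis, University of Chicago, 1982.

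\bibitem{dpt} G.~De~Palma and D.~Trevisan, \emph{The generalized strong subadditivity of the von Neumann entropy for bosonic quantum systems}, J. Math. Phys. \textbf{65} (2024).

\bibitem{dmv} S.~Dendrinos, A.~Mustata, and M.~Vitturi, \emph{A restricted $2$-plane transform related to Fourier restriction for surfaces of codimension $2$}, arXiv:2209.15530.

\bibitem{folland} G.~B.~Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem{flls} R.~L.~Frank, M.~Lewin, E.~H.~Lieb, and R.~Seiringer, \emph{Strichartz inequality for orthonormal functions}, J. Eur. Math. Soc. \textbf{16} (2014).

\bibitem{fulton} W.~Fulton, \emph{Intersection theory}, Springer, 1984.

\bibitem{gv} J.~Ginibre and G.~Velo, \emph{The global Cauchy problem for the nonlinear Schr\"odinger equation revisited}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{2} (1985).

\bibitem{oberlincond} P.~T.~Gressman, \emph{On the Oberlin affine curvature condition}, Duke Math. J. \textbf{168} (2019).

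\bibitem{testing} P.~T.~Gressman, \emph{Testing conditions for multilinear Radon-Brascamp-Lieb inequalities}, arXiv:2201.12201.

\bibitem{curvature} P.~T.~Gressman, \emph{Local curvature of maximally nondegenerate Radon-like transforms}, arXiv preprint (March 2023).

\bibitem{sublevel} P.~T.~Gressman, \emph{Generalized sublevel estimates for form-valued functions and related results for Radon-like transforms}, arXiv:2407.18860.

\bibitem{guth} L.~Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010).

\bibitem{kt} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem{kn} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem{liebgauss} E.~H.~Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. \textbf{102} (1990).

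\bibitem{liebradar} E.~H.~Lieb, \emph{Integral bounds for radar ambiguity functions and Wigner distributions}, J. Math. Phys. \textbf{31} (1990).

\bibitem{mock} G.~Mockenhaupt, \emph{Bounds in Lebesgue spaces of oscillatory integral operators}, Habilitationsschrift, Universit\"at Siegen, 1996.

\bibitem{sabin} J.~Sabin, \emph{The Hartree equation for infinite quantum systems}, Journ\'ees \'equations aux d\'eriv\'ees partielles (2014).

\bibitem{strichartz} R.~S.~Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. \textbf{44} (1977).

\bibitem{tomas} P.~A.~Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975).

\bibitem{williamson} J.~Williamson, \emph{On the algebraic problem concerning the normal forms of linear dynamical systems}, Amer. J. Math. \textbf{58} (1936).

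\bibitem{zhang} R.~Zhang, \emph{The endpoint perturbed Brascamp--Lieb inequalities with examples}, Anal. PDE \textbf{11} (2018).

\end{thebibliography}

\end{document}
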